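\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\OH}{\mathcal{O}_H}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Finite Cuntz--Pimsner Algebras]{Finiteness Properties of Cuntz--Pimsner Algebras over Commutative $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be any separable $C^*$-correspondence over $C_0(X)$. If $X$ has covering dimension $d$ and $n=\lfloor d/2\rfloor+1$, we prove that finiteness of $M_n(\OH)$ is equivalent to stable finiteness, quasidiagonality, and AF-embeddability of the Cuntz--Pimsner algebra $\OH$. This $n$ is optimal for every $d$, even among compact topological graphs without sinks twisted by a line bundle. In any dimension, the last three properties are equivalent to a condition on Hermitian forms over $X$, which takes the place of the pseudoloop condition for graphs.
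\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-correspondence $H$ over $C_0(X)$ is a continuous field of Hilbert spaces $(H_x)_{x\in X}$ together with a representation of $C_0(X)$ on each fibre. One may picture a basis of $H_x$ as the edges leaving $x$, and the spectrum of the representation as the set of their endpoints. For a topological graph this picture is exact. In general the edges can be spread out along a measure, or twisted by vector bundles as in \cite{Li}. The Cuntz--Pimsner algebra $\OH$ of \cite{PimsnerCorr, Katsura04} generalizes both graph algebras and crossed products by $\mathbb Z$.

An AF-embeddable $C^*$-algebra is quasidiagonal, and a quasidiagonal one is stably finite. Blackadar and Kirchberg \cite{BK} asked whether these implications can be reversed for separable nuclear algebras; see \cite{Survey} for a recent account. Building on Pimsner's theorem for homeomorphisms \cite{PimsnerAFE}, Schafhauser proved the following.

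\begin{theorem}[Theorem 6.7 in \cite{SchTG}]\label{thm:graphs}
For a topological graph $E$ with compact vertex and edge spaces and without sinks, these conditions are equivalent:
\begin{enumerate}
\item $C^*(E)$ is AF-embeddable;
\item $C^*(E)$ is quasidiagonal;
\item $C^*(E)$ is stably finite;
\item $C^*(E)$ is finite;
\item the source map is injective, and for each $\varepsilon>0$ every vertex lies on an $\varepsilon$-pseudoloop, that is, a closed chain of edges whose successive endpoints match up to $\varepsilon$.
\end{enumerate}
\end{theorem}

Conditions (1)--(3) are also equivalent for correspondences over AF-algebras \cite{SchCP}, by a reduction to Brown's theorem \cite{Brown}. This covers totally disconnected $X$, and Lima \cite{Lima} gives an explicit criterion for surjective local homeomorphisms of such spaces. There are general embedding theorems for traceless algebras \cite{Gabe} and for algebras with a faithful trace \cite{SchAF}, but $\OH$ need not belong to either class.

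We extend Theorem \ref{thm:graphs} to every correspondence over $C_0(X)$, with no hypothesis of compactness or finite generation and none on sinks or sources (Theorem \ref{thm:main}). The last two conditions have to change. Condition (4) becomes
\[ M_n(\OH) \text{ is finite, where } n=\lfloor \tfrac12\dim X\rfloor+1, \]
and for each value of $\dim X$ no smaller $n$ works (Theorem \ref{thm:sharp}). So finiteness itself suffices when $\dim X\le 1$, while in dimension two there is a twisted compact graph without sinks whose algebra is finite but not stably finite. Condition (5) becomes the absence of \emph{strict Lyapunov forms}, a matrix-valued version of attractor--repeller pairs. A condition on the underlying graph cannot do this job, since a Chern class can turn an infinite graph algebra into an AF-embeddable one.

The main step is a cancellation theorem for projections over $\OH$. For crossed products it follows from Rieffel's stable rank estimates \cite{Rieffel}, which rest on a Euclidean algorithm for Laurent polynomials. For a general correspondence we borrow two ideas from linear control theory instead. The staircase test for observability leads to cancellation, and the storage functions of Willems \cite{Willems} lead to Lyapunov forms. The examples exploit the same unstable $K$-theory as Clarke's finite algebra that is not stably finite \cite{Clarke}. The passage from stable finiteness to an embedding uses only nuclearity and the universal coefficient theorem (UCT) \cite{RS}. It combines \cite{SchAF} with Voiculescu's homotopy argument \cite{Voiculescu}, the extension method of \cite{Spielberg, BD}, and an intertwining in the style of \cite{Dadarlat, Ozawa}.

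Section \ref{sec:CP} fixes notation. Section \ref{sec:Cancellation} proves cancellation, Section \ref{sec:Lyapunov} treats Lyapunov forms, and Section \ref{sec:Embedding} constructs the embeddings. The main theorems are in Section \ref{sec:Finiteness}.

Spaces are locally compact, Hausdorff and second countable, and correspondences and their coefficient algebras are separable. A non-unital algebra is called finite when its unitization is. We abbreviate ``completely positive contractive'' and ``unital completely positive'' to c.p.c.\ and u.c.p.

\section{Cuntz--Pimsner Algebras}\label{sec:CP}

Let $H$ be a correspondence over $A_0$ with left action $\lambda$, and put $J=\lambda^{-1}(\mathbb K(H))\cap(\ker\lambda)^\perp$. Then $\OH$ is universal for Toeplitz representations that are covariant on $J$; see \cite{Katsura04}. Let $A$ and $B$ be obtained by adjoining units to $A_0$ and $\OH$. (If $A_0$ is unital and acts unitally, one may also take $A=A_0$ and $B=\OH$.) Now $H$ is a correspondence over $A$ with unital left action, and $B$ is universal for unital Toeplitz representations covariant on $J$. We regard $A$ and the tensor powers $H^{\otimes j}$ as subsets of $B$, so that $\xi^*\eta=\langle\xi,\eta\rangle$. The gauge action is denoted by $\gamma$.

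In a unital representation of $B$ on $\cH$, multiplication is an $A$-linear isometry $V\colon H\otimes_A\cH\to\cH$, and $J$ annihilates the \emph{defect space} $\cH_0=(\operatorname{ran}V)^\perp$. Every representation $\cH_0$ of $A/J$ occurs as a defect space, namely that of $\cF\otimes_A\cH_0$, where $\cF=\bigoplus_{j\ge0}H^{\otimes j}$ is the Fock module.

A rectangular matrix $y$ over $B$ is left-invertible exactly when it is injective in every representation. In this case let $\cok y$ be the Murray--von Neumann class of $1-y(y^*y)^{-1}y^*$. This class is unchanged by small perturbations, by multiplication with invertible matrices, and by passing to $y\oplus1$. Also $\cok(xy)=\cok x+\cok y$.

We will often \emph{linearize} by Higman's trick: the matrices
\[ \begin{pmatrix} y+ab&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix} y&a\\-b&1\end{pmatrix} \]
differ by invertible factors. Hence a left-invertible square matrix over $B$ has the same cokernel as one of the form
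\begin{equation}\label{eq:pencil}
x=\eta^*+x_0+\xi,\qquad x_0\in M_m(A),\quad \xi,\eta\in M_m(H).
\end{equation}
Call a matrix \emph{analytic} if its entries are finite sums of products of elements of $A\cup H$. An analytic matrix linearizes to one with entries in $A+H$.

\begin{lemma}\label{lem:UCT}
If $A$ is commutative and $B$ is stably finite, then $B$ embeds into a separable, unital, stably finite $C^*$-algebra whose quotients are all nuclear and satisfy the UCT.
\end{lemma}

\begin{proof}
Let $u,v$ generate an irrational rotation algebra $A_\theta$. As $A_\theta$ is AF-embeddable \cite{PV}, $B\otimes A_\theta$ is stably finite. Let $D$ be its subalgebra generated by $A'=A\otimes C^*(u)$ and $H\otimes v$. The gauge action embeds $B$ into $C(\mathbb T,B)=B\otimes C^*(v)$, with image inside $D$.

The closed span of $(H\otimes v)A'$ is a correspondence over $A'$. On $D$, conjugation by $1\otimes u$ agrees with $\gamma_{e^{2\pi i\theta}}\otimes\mathrm{id}$, so every ideal of $D$ is gauge invariant. Thus each quotient of $D$ is generated by a Toeplitz representation admitting a gauge action. By \cite[Theorem 7.1]{Katsura07} it is a Cuntz--Pimsner algebra over a commutative algebra. Such algebras are nuclear and satisfy the UCT \cite[Sections 7 and 8]{Katsura04}.
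\end{proof}

\section{Cancellation}\label{sec:Cancellation}

In this section $A=C(X)$ with $\dim X<2n$. Define open sets $X=X_0\supseteq X_1\supseteq\cdots$ by letting $C_0(X_j)$ be the closed span of $\langle H,C_0(X_{j-1})H\rangle$, which is also the closed span of $\langle H^{\otimes j},H^{\otimes j}\rangle$. For a graph, $X_j$ consists of the vertices that emit a path of length $j$. A \emph{cutoff in $X_j$} is a function in $C_c(X_j)$ with values in $[0,1]$.

\begin{lemma}\label{lem:generic}
\mbox{}
\begin{enumerate}
\item Let $\zeta,\sigma_1,\dots,\sigma_s$ lie in a Hilbert $A$-module. Suppose the $\sigma_l$ span at least $n$ dimensions at each point of a closed set $R$. Then there are arbitrarily small $f_l\in A$ such that $\zeta+\sum_l\sigma_lf_l$ has no zero on $R$.
\item The matrices $E\binom{1_k}{0}$ with $E\in GL_{k+n}(A)$ are dense in $M_{k+n,k}(A)$.
\end{enumerate}
\end{lemma}

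\begin{proof}
Since $\dim X<2n$, every map from a closed subset of $X$ to $\mathbb C^n$ is a uniform limit of maps avoiding $0$.

(1) Cover $R$ by finitely many closed sets, on each of which some $n$ of the $\sigma_l$ are independent. On such a set, consider the $n$ coordinates of the orthogonal projection of $\zeta+\sum_l\sigma_lf_l$ onto their span. Changing the corresponding $f_l$ changes these coordinates at will. So the tuples $(f_l)$ giving no zero on this set are open and dense, and we intersect.

(2) Perturb the first column so that its first $n$ entries have no common zero. There is at least one further row, so row operations turn this column into $e_1$. Delete the first row and column and use induction.
\end{proof}

The next lemma says that a generic linear system with $k$ states and $n$ outputs is observable wherever it can run for $k$ steps.

\begin{lemma}\label{lem:observable}
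Let $\chi$ be a cutoff in $X_k$. Any $\alpha\in M_k(H)$ and $\beta\in M_{n,k}(H)$ have arbitrarily small perturbations with the following property. If $B$ is represented on $\cH$, and $v\in\cH^k$ satisfies $\beta v=0$ and $\alpha v=\psi v$ for some $\psi\in A$, then $\chi v=0$.
\end{lemma}

\begin{proof}
The property is unaffected when $(\alpha,\beta)$ is replaced by $(g\alpha g^{-1},\beta g^{-1})$ with $g\in GL_k(A)$.

Put $\chi_k=\chi$. By compactness choose cutoffs $\chi_j$ in $X_j$ for $j=k-1,\dots,0$, with $\chi_0=1$, such that
\[ \chi_{j-1}(x)>0\quad\text{and}\quad(\chi_{j-1}H)_x\ne0\qquad\text{for all } x\in R_j:=\operatorname{supp}\chi_j. \]
Let $\Gamma_j$ be the $(n+j)\times k$ matrix consisting of the rows of $\beta$ followed by $\chi_1\alpha_1,\dots,\chi_j\alpha_j$, where $\alpha_i$ is the $i$th row of $\alpha$. Put $\zeta_i=\Gamma_{i-1}e_i$. Columns of different lengths are compared by padding with zeros. We arrange, for $i=1,\dots,k$ in turn, that
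\begin{equation}\label{eq:stair}
\zeta_i\text{ has no zero on }R_i,\qquad \langle\zeta_i,\Gamma_{i-1}e_l\rangle=0\text{ on }R_i\text{ for all }l>i.
\end{equation}

Assume \eqref{eq:stair} for $i<j$. The right $A$-module
\[ M=H^n\oplus\chi_1H\oplus\dots\oplus\chi_{j-1}H \]
contains $\zeta_1,\dots,\zeta_{j-1}$ and has fibres of dimension at least $n+j-1$ over $R_j$. On the neighbourhood $\{\chi_{j-1}>0\}$ of $R_j$, these $\zeta_i$ are non-zero and mutually orthogonal. Subtract from elements of $M$ their components along the $\zeta_i$, and cut off inside this neighbourhood. This gives finitely many $\sigma_l\in M$, orthogonal everywhere to $\zeta_1,\dots,\zeta_{j-1}$, that span at least $n$ dimensions at each point of $R_j$.

By Lemma \ref{lem:generic}(1), adding $\sum_l\sigma_lf_l$ with small $f_l$ makes $\zeta_j$ non-zero on $R_j$. This is effected by a small change in the $j$th columns of $\alpha$ and $\beta$. By orthogonality it preserves \eqref{eq:stair} for $i<j$.

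Next, for $l>j$ choose $c_l\in A$ equal to $\langle\zeta_j,\Gamma_{j-1}e_l\rangle/\langle\zeta_j,\zeta_j\rangle$ on $R_j$, and change coordinates by $g=1+\sum_{l>j}c_le_{jl}$. Left multiplication by $g$ alters only the $j$th row of $\alpha$, which does not occur in $\Gamma_{j-1}$. Right multiplication by $g^{-1}$ replaces $\Gamma_{j-1}e_l$ with $\Gamma_{j-1}e_l-\zeta_jc_l$ for $l>j$. Now \eqref{eq:stair} holds for $i\le j$. Each change of coordinates is fixed before the later perturbations are chosen, so the total perturbation is small in the original coordinates.

Finally, let $v$ be as in the statement, and suppose $\chi_lv_l=0$ for $l<i$. Then $\Gamma_{i-1}v=0$, and so
\[ \sum_l\chi_i\langle\zeta_i,\Gamma_{i-1}e_l\rangle v_l=0. \]
The terms with $l>i$ vanish by \eqref{eq:stair}. Those with $l<i$ vanish because $\chi_i\in A\chi_l$. Hence $\chi_iv_i=0$. By induction this holds for all $i$, and therefore $\chi v=0$.
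\end{proof}

\begin{lemma}\label{lem:analytic}
If $y\in M_{k+n,k}(B)$ is analytic and left-invertible, then $\cok y=n[1]$.
\end{lemma}

\begin{proof}
After linearizing, which may increase $k$, and applying Lemma \ref{lem:generic}(2), we may assume $y=\binom{1+\alpha}{\beta}$ with $\alpha$ and $\beta$ matrices over $H$. Since $(\alpha^k)^*\alpha^k\in M_k(C_0(X_k))$, there is a cutoff $\chi$ in $X_k$ with $\|\alpha^k(1-\chi)\|<1$. Perturb $\alpha$ and $\beta$ as in Lemma \ref{lem:observable}, keeping this inequality and the cokernel.

Put $y_s=\binom{1+s\alpha}{s\beta}$. If $0<s\le1$ and $y_sv=0$, then $\chi v=0$. Thus $v=(-s)^k\alpha^k(1-\chi)v$, which forces $v=0$. So $(y_s)_{0\le s\le1}$ is a path of left-invertible matrices from $\binom{1}{0}$ to $y$.
\end{proof}

\begin{theorem}\label{thm:cancel}
If $x\in M_m(B)$ is left-invertible, then $\cok x+n[1]=n[1]$. In particular, if $M_n(B)$ is finite, then $B$ is stably finite.
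\end{theorem}

\begin{proof}
We may assume that $x$ has the form \eqref{eq:pencil} and that $k=m-n\ge1$. After a small perturbation of $\eta$, there are cutoffs $u_j$ in $X_j$, with $u_0=1$, such that
\begin{equation}\label{eq:nilpotent}
u_{j-1}\eta(1-u_j)=0,\qquad 1\le j\le k.
\end{equation}
Indeed, given $u_{j-1}$, take a cutoff $u'$ in $X_{j-1}$ with $u'u_{j-1}=u_{j-1}$, and a cutoff $w$ in $X_j$ for which $u'\eta(1-w)$ is small. Subtract $u'\eta(1-w)$ from $\eta$, and choose $u_j$ with $u_jw=w$. The earlier relations survive because $A$ is commutative.

Choose a cutoff $\chi$ in $X_k$ with $\chi u_k=u_k$. Take $\alpha,\beta$ as in Lemma \ref{lem:observable} with $\|\alpha\|<1$, and put
\[ t=\begin{pmatrix}1-\chi+\alpha\\ \beta\end{pmatrix}\in M_{m,k}(B). \]
If $tv=0$, then $\chi v=0$, so $v=-\alpha v$ and $v=0$. Thus $t$ is left-invertible, and $\cok t=n[1]$ by Lemma \ref{lem:analytic}. It remains to show that $y=xt$ also has cokernel $n[1]$.

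We have
\[ y=\eta^*\theta+y_0+y_+, \]
where $\theta=(1-\chi)\binom{1_k}{0}$, the matrix $y_0$ has entries in $A$, and $y_+$ has entries in the span of the $H^{\otimes i}$ with $i\ge1$. We remove $\eta^*\theta$ in $k$ steps. At step $j$ the matrix $\theta$ is a multiple of $u_{j-1}$, so $(1-u_j)\eta^*\theta=0$ by \eqref{eq:nilpotent}. Perturb $y_0$ so that it has a left inverse $\ell$ over $A$, and put $\nu=\eta^*\theta\ell(1-u_j)$. Then $\nu^2=0$, so $1-\nu$ is invertible, and
\[ (1-\nu)y=\eta^*\theta u_j+y_0+y_+-\nu y_+ . \]
Since $\nu y_+$ is analytic, this has the same form as $y$, with $\theta u_j$ in place of $\theta$. After $k$ steps $\theta$ is a multiple of $u_k(1-\chi)=0$. The resulting matrix is analytic, and Lemma \ref{lem:analytic} applies.
\end{proof}

\section{Lyapunov Forms}\label{sec:Lyapunov}

Here $A$ need not be commutative. Let $\Theta$ be a self-adjoint operator on a Hilbert module, and $w$ an adjointable map into that module. We say $\Theta$ is \emph{positive on $w$} if $w^*\Theta w$ is positive and invertible. The module is then the direct sum of the range of $w$ and its $\Theta$-orthogonal complement. We call $w$ \emph{maximal} if $\Theta$ is negative semidefinite on this complement, that is, if
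\begin{equation}\label{eq:schur}
\Theta-\Theta w(w^*\Theta w)^{-1}w^*\Theta\le0.
\end{equation}
Write $\iota$ for the inclusion of the first $m$ coordinates into $A^{2m}$ or $H^{2m}$.

\begin{definition}
A \emph{Lyapunov form} for $H$ consists of a self-adjoint $Q\in M_{2m}(A)$ and an adjointable map $w\colon H^m\oplus A^m\to H^{2m}\oplus A^{2m}$ such that
\begin{enumerate}
\item[(a)] $w-(\iota\oplus0)$ is compact,
\item[(b)] $\lambda(Q)\oplus(-Q)$ is positive on $w$, and
\item[(c)] the image of $Q$ in $M_{2m}(A/J)$ is positive on $\iota$.
\end{enumerate}
It is \emph{strict} if $w$ fails to be maximal in (b), or $\iota$ fails to be maximal in (c).
\end{definition}

\begin{example}
Let $H=A=C(X)$ and $\lambda(a)=a\circ\varphi$ for a homeomorphism $\varphi$. Suppose $q\in A$ is real and $\varphi(\{q\ge0\})\subseteq\{q>0\}$. Then $Q=\operatorname{diag}(1,q)$ and
\[ w(v',v)=\big((v',(q\circ\varphi)_+v),\,(0,q_-v)\big) \]
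give a Lyapunov form. It is strict exactly when $q(x)<0<q(\varphi(x))$ for some $x$. These are the compressions that obstruct finiteness in \cite{PimsnerAFE}.
\end{example}

\begin{theorem}\label{thm:Lyapunov}
The algebra $B$ is stably finite if and only if $H$ has no strict Lyapunov form.
\end{theorem}

\begin{proof}
We first attach a matrix to a Lyapunov form $(Q,w)$. Let $w_1,w_2$ be the components of $w$ in $H^{2m}$ and $A^{2m}$, and represent $B$ on $\cH$. For $y=(y_1,y_2)\in\cH^m\oplus\cH^m$, put $r=(V^*y_1,y_2)$ and
\[ p(y)=\big(Vw_1r+\iota(1-VV^*)y_1,\ w_2r\big)\in\cH^{2m}\oplus\cH^{2m}. \]
Let $x_wy$ be the first component of $p(y)$ minus the second. By (a), $x_w$ is an element of $M_{2m}(B)$ depending only on $w$.

Give $\cH^{2m}\oplus\cH^{2m}$ the Hermitian form $[\cdot,\cdot]$ defined by $Q\oplus(-Q)$. It vanishes on the diagonal $\Delta$. Split the first summand using $\cH=V(H\otimes_A\cH)\oplus\cH_0$. The form becomes the orthogonal sum of the forms induced by (b) and (c), and the range $\cP$ of $p$ becomes the sum of the ranges of $w$ and $\iota$. Hence $[p(y),p(y)]\ge c\|y\|^2$ for some $c>0$. If $x_wy=0$, then $p(y)\in\Delta$, so $y=0$. Thus $x_w$ is left-invertible.

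Suppose $(Q,w)$ is strict. Choose a representation that is faithful on $A$ and whose defect space is faithful for $A/J$. There is then a vector $z$, orthogonal to $\cP$ for the form, with $[z,z]>0$. If $x_w$ were surjective, we could write $z-p(y)\in\Delta$ for some $y$. This would give $0=[z,z]+[p(y),p(y)]>0$. So $x_w$ is not invertible, and $B$ is not stably finite.

Conversely, suppose $B$ is not stably finite. Then there is a non-invertible $x$ of the form \eqref{eq:pencil} with $x^*x\ge2\delta>0$. Define
\[ w(v',v)=\big((v',\xi v),\ (v,-x_0v-\eta^*v')\big),\qquad v'\in H^m,\ v\in A^m. \]
Condition (a) holds, and $x_w=\left(\begin{smallmatrix}1&-1\\ \eta^*&x_0+\xi\end{smallmatrix}\right)$ is not invertible. We now construct $Q$.

Let $\tilde x$ be the operator on $\cF^m$ given by \eqref{eq:pencil}, and write $|f|^2=\langle f,f\rangle$. Put $\cF_+=\bigoplus_{j\ge1}H^{\otimes j}=\cF\otimes_AH$. A finitely supported $f\in\cF_+^m$ defines a column over $B$, and $x$ multiplies this column as $\tilde x$ does. Averaging $(xf)^*(xf)\ge2\delta f^*f$ over the gauge action gives $|\tilde xf|^2\ge2\delta|f|^2$. Therefore the form
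\[ N(v,u,f)=|\tilde x(v+f)+u|^2-\delta|v+f|^2,\qquad v,u\in A^m,\ f\in\cF_+^m, \]
is uniformly positive in $f$. Its Schur complement is a self-adjoint $Q_0\in M_{2m}(A)$ with $Q_0(v,u)=\min_fN(v,u,f)$; here and below we identify an operator with its quadratic form. The Fock representation descends to $B$ modulo $J$, so $Q_0(v,0)\ge0$ modulo $J$.

Write $f=v'+f'$, where $v'\in H^m$ is the component of degree one. Separating degree zero from the rest gives
\[ N(v,u,f)=|x_0v+\eta^*v'+u|^2-\delta|v|^2+(N\otimes1_H)(v',\xi v,f'). \]
The minimum of the last term over $f'$ is $\lambda(Q_0)(v',\xi v)$. Taking $u=-x_0v-\eta^*v'$, we obtain
\[ \lambda(Q_0)(v',\xi v)-Q_0(v,u)\ge\delta|v|^2. \]
So $Q=Q_0+\frac\delta2\iota\iota^*$ satisfies $w^*(\lambda(Q)\oplus(-Q))w\ge\delta/2$, and $\iota^*Q\iota\ge\delta/2$ modulo $J$. Thus $(Q,w)$ is a Lyapunov form, and so is $(Q-\varepsilon,w)$ for small $\varepsilon>0$.

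If $Q$ is not invertible, it kills a unit vector $s$ in some representation of $A$. For $Q-\varepsilon$, the left side of \eqref{eq:schur} takes the value $\varepsilon-O(\varepsilon^2)$ at $(0,s)$. Hence $(Q-\varepsilon,w)$ is strict for small $\varepsilon$.

If $Q$ is invertible, choose a representation and a vector $z\ne0$ orthogonal to the range of $x_w$. Then $z'=(Q^{-1}z,Q^{-1}z)$ lies in the complement $\cP^\perp$ for the form, and $[z',z']=0$. If $(Q,w)$ were not strict, the form would be semidefinite on $\cP^\perp$. By the Cauchy--Schwarz inequality, $z'$ would be orthogonal to $\cP+\cP^\perp$, which is the whole space. This is impossible, since $Q\oplus(-Q)$ is invertible.
\end{proof}

\section{Embeddings into AF-Algebras}\label{sec:Embedding}

Throughout this section, $D$ is an algebra as in Lemma \ref{lem:UCT}: it is separable, unital and stably finite, and its quotients are nuclear and satisfy the UCT. A \emph{gap} in a chain of ideals is a pair $I\subsetneq I'$ of members with no member strictly between them.

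\begin{lemma}\label{lem:chain}
There is a chain $\Lambda$ of closed ideals of $D$, containing $0$ and $D$ and closed under intersections and closures of unions, with the following property. For each gap $I\subsetneq I'$ there is a densely defined lower semicontinuous trace $\tau$ on $I'$, with kernel $I$, such that $\tau_*$ vanishes on the image of the index map $K_1(D/I')\to K_0(I')$.
\end{lemma}

\begin{proof}
In the Cuntz semigroup $\Cu(D)$ we never have $y+c\ll y$ with $c\ne0$. Otherwise $y$ would be compact, hence the class of a projection \cite{BC}, and this projection would be infinite.

Consider the following inequalities in unknowns $d(a)$, $a\in\Cu(D)$, with $d(0)=0$:
\begin{equation}\label{eq:farkas}
\textstyle\sum_id(a_i)\le\sum_jd(b_j)\qquad\text{whenever}\qquad\sum_ia_i\ll\sum_jb_j.
\end{equation}
Each finite subsystem has a rational solution with $d(a)>0$ for $a\ne0$. If not, Farkas' lemma gives a sum of these relations whose left side is formally its right side plus a non-zero term, and we have just excluded this. Taking an ultraproduct, we get a solution of the whole system in a totally ordered abelian group, again with $d(a)>0$ for $a\neq0$.

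For a convex subgroup $\Gamma$, the set of $a$ such that $d(a')\in\Gamma$ for all $a'\ll a$ is an ideal of $\Cu(D)$, by \eqref{eq:farkas}. It corresponds to a closed ideal $I_\Gamma$ of $D$. The map $\Gamma\mapsto I_\Gamma$ preserves intersections and takes unions to closures of unions. Let $\Lambda$ be its range.

Given a gap, let $\Gamma$ be largest with $I_\Gamma=I$, and $\Gamma'$ smallest with $I_{\Gamma'}=I'$. No convex subgroup lies strictly between them, so $\Gamma'/\Gamma$ embeds into $\mathbb R$ as an ordered group. Let $\bar d$ be the resulting real value of $d$. By \eqref{eq:farkas}, the map $a\mapsto\sup_{a'\ll a}\bar d(a')$ on $\Cu(I')$ is additive and monotone, and it preserves suprema. It is finite on compactly contained elements and vanishes exactly on $\Cu(I)$. By \cite{ERS, Haagerup}, it is the dimension function $d_\tau$ of a densely defined lower semicontinuous trace $\tau$ with kernel $I$.

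Let a contraction $v\in M_N(D)$ be unitary modulo $I'$. For $0<\varepsilon<1$ let $a_\varepsilon$ and $b_\varepsilon$ be the classes of $(1-v^*v-\varepsilon)_+$ and $(1-vv^*-\varepsilon)_+$. For $\varepsilon<\varepsilon'<1$, put $z=[(v^*v-1+\varepsilon')_+]=[(vv^*-1+\varepsilon')_+]$. Then
\[ N[1]+a_{\varepsilon'}\le z+b_\varepsilon+a_{\varepsilon'}\le N[1]+b_\varepsilon. \]
Applying \eqref{eq:farkas}, cancelling $Nd([1])$, and letting $\varepsilon'\downarrow\varepsilon$ gives $d_\tau(a_\varepsilon)\le d_\tau(b_\varepsilon)$. By symmetry these numbers are equal. Their difference is the value of $\tau_*$ on the index of $v$.
\end{proof}

Fix $\Lambda$. The functions $I\mapsto\|b+I\|$ are monotone on $\Lambda$, and continuous along intersections and closures of unions. So there are only countably many gaps, and the following hold.
\begin{enumerate}
\item[($\Lambda1$)] Every sequence in $\Lambda$ has a subsequence $(I_i)$ that \emph{converges} to some $I\in\Lambda$, meaning that $\|b+I_i\|\to\|b+I\|$ for all $b$.
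\item[($\Lambda2$)] Given a finite set $F\subseteq D$ and $\varepsilon>0$, every finite subchain extends to a finite subchain in which each step is a gap of $\Lambda$ or changes $\|b+I\|$ by less than $\varepsilon$ for all $b\in F$.
\end{enumerate}
For ($\Lambda1$), take a monotone subsequence. For ($\Lambda2$), take finitely many closely spaced thresholds $c$. For each, adjoin the least $I$ with $\sum_{b\in F}\|b+I\|\le c$ and the closure of the union of all smaller members. These two ideals coincide or form a gap.

For each gap put $L=I'/I$, and let $\mathcal Q$ be the universal UHF algebra. There is a full hereditary subalgebra $L_0\subseteq L\otimes\mathcal Q$ on which $\tau$ is bounded: tensor a generating sequence of positive elements of the Pedersen ideal with orthogonal projections of rapidly decreasing trace. By \cite[Theorem A]{SchAF}, a separable nuclear algebra with the UCT and a faithful tracial state has a trace-preserving embedding into a simple unital AF-algebra with unique trace. Apply this to the unitization of each $L_0$, and let $\Bbbk\subseteq\mathbb R$ be a countable field containing the traces of all projections in the resulting AF-algebras. They all embed unitally into the AF-algebra $W$ with ordered group $K_0(W)=\Bbbk$ and order unit $1$. Put $\cW=W\otimes\mathbb K$.

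For a c.p.c.\ map $\Phi\colon D\to M(\cW)$, let $\Phi^\infty$ be the infinite repeat of $\Phi\oplus0$. Put $\pi_I=\pi^\infty$, where $\pi$ is a faithful representation of $D/I$ in $\mathbb B(\ell^2)\subseteq M(\cW)$. We use the theorem of Elliott and Kucerovsky \cite{EK} in the following form. The extension involved is purely large because $\cW$ is simple.

\begin{fact}\label{fact:absorb}
If $C\subseteq M(\cW)$ is a separable unital subalgebra, then every nuclear u.c.p.\ map $C\to M(\cW)$ is a pointwise limit of compressions, by isometries, of the infinite repeat of the inclusion. If $\psi\colon D\to M(\cW)$ is a homomorphism with kernel $I$, then $\psi^\infty$ is absorbing for $D/I$. In particular, it is unitarily equivalent to $\pi_I$ modulo $\cW$.
\end{fact}

\begin{lemma}\label{lem:close}
Let $\Phi_i\colon D\to M(\cW)$ be asymptotically multiplicative c.p.c.\ maps with $\|\Phi_i(b)\|\to\|b+I\|$ for all $b$. Then there are unitaries $U_i$ with $U_i\Phi_i^\infty U_i^*\to\pi_I$ pointwise in norm.
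\end{lemma}

\begin{proof}
Add a zero summand to $\Phi_i$, adjoin a unit to $D$, and extend all maps unitally. Composing with a u.c.p.\ section of the quotient map, we may assume $I=0$. By Fact \ref{fact:absorb}, $\Phi_i^\infty$ is asymptotically a compression of $\pi_I$.

In the other direction, nuclearity lets us approximate $\pi_I$ by $\beta\alpha$, with u.c.p.\ maps $\alpha\colon D\to M_r$ and $\beta\colon M_r\to M(\cW)$. The maps $\Phi_i\otimes\mathrm{id}_{M_r}$ are asymptotically isometric. By Smith's lemma and Arveson's theorem (see \cite[Appendix B]{BO}), there are u.c.p.\ maps $\Psi_i\colon C^*(\Phi_i(D))\to M_r$ with $\Psi_i\Phi_i\to\alpha$. Fact \ref{fact:absorb}, applied to $\beta\Psi_i$, shows that $\pi_I$ is asymptotically a compression of $\Phi_i^\infty$.

All these maps are asymptotically multiplicative, so the compressions are asymptotically direct summands. Each of $\pi_I$ and $\Phi_i^\infty$ is equivalent to two copies of itself. Hence both are asymptotically equivalent to $\pi_I\oplus\Phi_i^\infty$.
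\end{proof}

\begin{lemma}\label{lem:gap}
For each gap $I\subsetneq I'$ there is a homomorphism $\psi\colon D\to M(\cW)$ with kernel $I$ such that $\psi-\pi_{I'}$ takes values in $\cW$.
\end{lemma}

\begin{proof}
The hereditary subalgebra of $W$ generated by $L_0$ is stably isomorphic to $W$. So there is a non-degenerate embedding $L\otimes\mathcal Q\otimes\mathbb K\cong L_0\otimes\mathbb K\to\cW$ that pulls the trace back to a multiple of $\tau$. Extend it to multipliers, and let $\psi_0(b)$ be the image of $b\otimes1\otimes e_{11}$.

Since $\psi_0(I')\subseteq\cW$, the map $\psi_0$ defines an extension of $D/I'$ by $\cW$. Its index map is zero by Lemma \ref{lem:chain}. As $K_1(\cW)=0$ and $K_0(\cW)$ is divisible, the UCT shows that its class in $\operatorname{Ext}$ vanishes. By absorption, a unitary conjugate $\psi$ of $\psi_0\oplus\pi_{I'}$ agrees with $\pi_{I'}$ modulo $\cW$.
\end{proof}

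\begin{lemma}\label{lem:QD}
For every $I\in\Lambda$, the quotient $D/I$ is quasidiagonal.
\end{lemma}

\begin{proof}
Fix a finite set $F\subseteq D$ and $\varepsilon>0$. Call a c.p.c.\ map $\Phi\colon D/I\to M(\cW)$ \emph{admissible} if
\[ \|\Phi(ab)-\Phi(a)\Phi(b)\|<\varepsilon\quad\text{and}\quad\|\Phi(b)\|>\|b+I\|-\varepsilon\qquad(a,b\in F). \]
By ($\Lambda1$), ($\Lambda2$) and Lemma \ref{lem:close}, there is a chain $I=I_N\subsetneq\dots\subsetneq I_0=D$ in $\Lambda$ in which each step is a gap or has $\pi_{I_j}$ within $\sqrt\varepsilon$ on $F$ of a unitary conjugate of $\pi_{I_{j-1}}$. We find, for $j=N,\dots,0$, an admissible $\Phi$ that agrees with $\pi_{I_j}$ modulo $\cW$. For $j=0$ this map takes values in the AF-algebra $\cW$, which proves the lemma. For $j=N$ take $\pi_I$. Suppose $\Phi$ has been found for $j$.

If the next step is a gap, take $\psi$ from Lemma \ref{lem:gap}. After conjugating, $\Phi$ agrees with $\psi^\infty$ modulo $\cW$. The projections onto the first $M$ copies asymptotically commute with $\Phi$. For large $M$ the compression of $\Phi$ is therefore admissible. Up to unitary equivalence, it agrees with $\pi_{I_{j-1}}$ modulo $\cW$.

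Otherwise, let $\pi'$ be the nearby conjugate of $\pi_{I_{j-1}}$. Let $h$ run through an approximate unit of $\cW$ that is quasicentral for $\Phi$ and $\pi'$, and put
\[ \Phi'=h^{1/2}\Phi h^{1/2}+(1-h)^{1/2}\pi'(1-h)^{1/2}. \]
Then $\Phi'$ agrees with $\pi'$ modulo $\cW$, and $\Phi'\to\Phi$ pointwise strictly. Up to terms tending to zero, $\Phi'(ab)-\Phi'(a)\Phi'(b)$ equals
\[ h\big(\Phi(ab)-\Phi(a)\Phi(b)\big)+h(1-h)\big(\Phi(a)-\pi'(a)\big)\big(\Phi(b)-\pi'(b)\big). \]
The first term converges to an element of $\cW$ of norm less than $\varepsilon$. The second tends strictly to zero, and the upper limit of its norm is at most $\varepsilon/4$. The two terms are asymptotically orthogonal, so $\Phi'$ is eventually admissible.
\end{proof}

We now make these approximations compatible. A \emph{block} is a c.p.c.\ map $D\to\cW$. For a finite set $F\subseteq D$, let
\[ d_F(\theta,\theta')=\inf_U\max_{b\in F}\|U\theta(b)U^*-\theta'(b)\|, \]
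where $U$ runs over the unitaries of $M(\cW)$. For $c\in\Bbbk_+$, let $c\theta$ be $\theta$ followed by an endomorphism of $\cW$ that multiplies $K_0$ by $c$. By the classification of maps between AF-algebras, \emph{combinations} $\bigoplus_ic_i\theta_i$ obey the usual rules of arithmetic up to $d_F$-distance zero. The distance between two combinations with the same coefficients is at most the \emph{maximum} of the distances between corresponding terms.

Fix increasing finite sets $F_m$ with dense union in the unit ball of $D$. A block $\theta$ is \emph{$m$-good at $I$} if
\[ \|\theta(ab)-\theta(a)\theta(b)\|\le1/m\quad\text{and}\quad\|\theta(b)\|\le\|b+I\|+1/m\qquad(a,b\in F_m). \]
It is \emph{$m$-full at $I$} if also $\|\theta(b)\|\ge\|b+I\|-1/m$ on $F_m$. By Lemma \ref{lem:QD}, such blocks exist for all $m$ and all $I\in\Lambda$.

\begin{lemma}\label{lem:blocks}
For every $l$, the following hold for all sufficiently large $m$. Let $I\in\Lambda$, and let $\rho$ be $m$-full at $I$.
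\begin{enumerate}
\item If $\theta$ is $m$-good at $I$, then $d_{F_l}(c\rho,\theta\oplus\theta')<1/l$ for some $c>0$ and some $\theta'$ that is $l$-good at $I$.
\item There is a finite set $R\ni\rho$ of $l$-good blocks at $I$ such that, whenever $\theta$ is $m$-good at $I$, we have $d_{F_l}(\theta\oplus c\rho,\zeta)<1/l$ for some $c\ge0$ and some combination $\zeta$ of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both $\rho$ and $\theta\oplus\rho$ are $m$-full at $I$. By ($\Lambda1$) and Lemma \ref{lem:close}, their infinite repeats are, up to unitary equivalence, as close as we like on a given finite set once $m$ is large. So some projection $q\in\cW$ almost commutes with $\rho^\infty$ and cuts out a near copy of $\theta$. We may perturb $q$ to lie under the projection $P$ onto the first $c$ copies, for some integer $c$. Take $\theta'=(P-q)\rho^\infty(P-q)$.

(2) Suppose this fails for a sequence of values of $m$, with data $I_m$ and $\rho_m$. We may assume $I_m$ converges to some $I\in\Lambda$. Choose self-adjoint matrices $h_1,h_2,\dots$ over $D$ lifting projections that generate $K_0(D/I)$. To each $m$-good $\theta$ at $I_m$ attach a complement $\theta'$ as in (1), with $l$ replaced by a number tending to infinity with $m$.

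Let $j(m)\to\infty$ sufficiently slowly. Then all the $\theta(h_i)$ and $\theta'(h_i)$ with $i\le j(m)$ are close to projections. Their classes form vectors $[\theta],[\theta']\in\Bbbk^{j(m)}$, and $[\theta]+[\theta']$ is a multiple of $[\rho_m]$. Let $R_m$ consist of $\rho_m$, finitely many $\theta$ whose vectors span the same space as all the $[\theta]$, and their complements. For large $m$ these blocks are $l$-good, so some $\theta_m$ violates the conclusion for $R_m$. Expand $[\theta_m]$ in the spanning set and trade negative coefficients for complements. This gives
\[ [\theta_m\oplus c_m\rho_m]=[\zeta_m] \]
for some $c_m\ge0$ and some combination $\zeta_m$ of $R_m$.

After an arbitrarily small perturbation and a common rescaling, both blocks take values in $W\otimes e_{11}$. They then define homomorphisms $\varphi,\varphi'\colon D/I\to W_\omega$ into an ultrapower, which agree on $K_0$. As $K_1(W_\omega)=0$ and $K_0(W_\omega)$ is divisible, the UCT shows that they have the same $KK$-class. The scalar representation $\pi_I$ is absorbing by Kasparov's theorem \cite{Kasparov}. So the stable uniqueness theorem of Dadarlat and Eilers \cite{DE} shows that $\varphi\oplus\pi_I$ and $\varphi'\oplus\pi_I$ are approximately unitarily equivalent, through unitaries in the unitization of $W_\omega\otimes\mathbb K$.

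Lift one such unitary to a sequence in the unitization of $\cW$, and use Lemma \ref{lem:close} to replace $\pi_I$ with $\rho_m^\infty$. Each lifted unitary is almost scalar outside finitely many copies of $\rho_m$, so we may discard the other copies. Undoing the rescaling, we get
\[ d_{F_l}(\theta_m\oplus(c_m+c)\rho_m,\ \zeta_m\oplus c\rho_m)<1/l \]
for some large $m$ and some $c$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:embed}
The algebra $D$ is AF-embeddable.
\end{theorem}

\begin{proof}
Choose integers with $l_1=2$, $m_n\ge l_n$ and $l_{n+1}\ge2m_n$, such that Lemma \ref{lem:blocks} holds for $(l,m)=(l_n,m_n)$ and for $(l,m)=(2m_n,l_{n+1})$. By ($\Lambda2$), choose increasing finite chains $\Lambda_n\subseteq\Lambda$ from $0$ to $D$ in which each step is a gap or changes the norms on $F_{m_n}$ by at most $1/(2m_n)$.

For $I\in\Lambda_n\setminus\{D\}$ we choose an $l_{n+1}$-full block $\rho_n(I)$ at $I$, in such a way that
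\begin{equation}\label{eq:split}
d_{F_{l_n}}\big(\rho_{n+1}(I),\ c\rho_n(I)\oplus\eta\big)\le1/l_n
\end{equation}
for some $c>0$ and some $\eta$ that is $m_n$-good at the next larger member $I'$ of $\Lambda_n$. If $I\subsetneq I'$ is not a gap, this is automatic from Lemma \ref{lem:blocks}(1) and the smallness of the step. If it is a gap, take $\psi$ from Lemma \ref{lem:gap}. Since $D/I'$ is quasidiagonal, $\cW$ has an increasing approximate unit of projections $(e_i)$ that is quasicentral for $\pi_{I'}$, and hence for $\psi$. Put $\rho_n(I)=e_i\psi e_i$, where $i=i(n)$ increases sufficiently fast. Then \eqref{eq:split} holds with $c=1$ and with $\eta$ the compression of $\psi$ by $e_{i(n+1)}-e_{i(n)}$.

Let $R_n(I)\ni\rho_n(I)$ be the finite set from Lemma \ref{lem:blocks}(2), with $l=l_n$. We define finite families $\cB_n$ recursively. For each $I$ and each $\theta\in R_n(I)$, the family $\cB_n$ will have one member, of the form
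\begin{equation}\label{eq:tower}
\theta\oplus\bigoplus_{K\in\Lambda_n,\ I\subseteq K\ne D}c_K\,\rho_n(K).
\end{equation}
We require each member of $\cB_{n+1}$ to be within $2/l_n$ on $F_{l_n}$ of a combination of $\cB_n$. For $\cB_1$ take all $c_K=0$.

Suppose $\cB_n$ is given. Write $\Lambda_n$ as $D=I_0\supsetneq I_1\supsetneq\dots\supsetneq I_N=0$, and put $\rho_i=\rho_n(I_i)$. Since \eqref{eq:tower} is triangular, we have the following.
\begin{enumerate}
\item[$(*)$] Let $\zeta_i$ be a combination of $R_n(I_i)$ for $1\le i\le j$. Then $\bigoplus_{i=1}^j(\zeta_i\oplus\mu_i\rho_i)$ is a combination of $\cB_n$, provided each $\mu_i$ is large enough in terms of $\zeta_i,\dots,\zeta_j$ and $\mu_{i+1},\dots,\mu_j$.
\end{enumerate}
Let $\theta\in R_{n+1}(I)$, and let $I_j$ be the smallest member of $\Lambda_n$ containing $I$. Either $I=I_j$, or $I$ lies strictly inside a step, which then is not a gap. In both cases $\theta$ is $m_n$-good at $I_j$. Let $c_i$ and $\eta_i$ be given by \eqref{eq:split} for $I_i$. For any $t_1,\dots,t_j\in\Bbbk_+$, the block
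\[ \beta=\theta\oplus\bigoplus_{i=1}^jt_i\,\rho_{n+1}(I_i) \]
is within $1/l_n$ on $F_{l_n}$ of
\[ \theta_0\oplus\bigoplus_{i=1}^j(\theta_i\oplus t_ic_i\rho_i),\qquad\text{where }\theta_j=\theta\text{ and }\theta_i=t_{i+1}\eta_{i+1}\text{ for }i<j. \]
Each $\theta_i$ is $m_n$-good at $I_i$. In particular, $\theta_0$ is within $1/l_n$ of zero. Choose $t_j,t_{j-1},\dots,t_1$ successively large. By Lemma \ref{lem:blocks}(2), $\theta_i\oplus t_ic_i\rho_i$ is within $1/l_n$ of some $\zeta_i\oplus\mu_i\rho_i$, where $\zeta_i$ depends only on $\theta_i$, and $\mu_i$ is as large as $(*)$ requires. Thus $\beta$ is within $2/l_n$ of a combination of $\cB_n$. We take it as the member of $\cB_{n+1}$ belonging to $\theta$.

Let $C_n=\bigoplus_{\beta\in\cB_n}\cW$, and let $\varphi_n\colon D\to C_n$ have the members of $\cB_n$ as its coordinates. The combinations just found give homomorphisms $\kappa_n\colon C_n\to C_{n+1}$ with
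\[ \|\kappa_n\varphi_n(b)-\varphi_{n+1}(b)\|\le3/l_n\le3\cdot2^{-n}\qquad(b\in F_{l_n}). \]
So the $\varphi_n$ converge to a homomorphism from $D$ into the AF-algebra $\varinjlim(C_n,\kappa_n)$. It is isometric, because $\rho_n(0)$ is a summand of a member of $\cB_n$.
\end{proof}

\section{Finiteness}\label{sec:Finiteness}

\begin{theorem}\label{thm:main}
Let $H$ be a $C^*$-correspondence over $C_0(X)$. The following are equivalent, where \textup{(4)} is omitted if $X$ has infinite covering dimension:
\begin{enumerate}
\item $\OH$ is AF-embeddable;
\item $\OH$ is quasidiagonal;
\item $\OH$ is stably finite;
\item $M_n(\OH)$ is finite for $n=\lfloor\frac12\dim X\rfloor+1$;
\item $H$ has no strict Lyapunov form.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are standard \cite[Section 7.1]{BO}. Adjoining a unit changes neither the finiteness conditions nor the dimension of the spectrum. So $(4)\Rightarrow(3)$ is Theorem \ref{thm:cancel}, and $(3)\Leftrightarrow(5)$ is Theorem \ref{thm:Lyapunov}. Lemma \ref{lem:UCT} and Theorem \ref{thm:embed} give $(3)\Rightarrow(1)$.
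\end{proof}

\begin{remark}
To compare (5) with pseudoloops, let $H$ come from a compact topological graph with range and source maps $r$ and $s$, possibly twisted by a line bundle over the edges. For a Lyapunov form $(Q,w)$, let $f(x)+m$ and $g(x)+m$ be the numbers of positive and of non-negative eigenvalues of $Q(x)$. Then $f$ is lower semicontinuous and $g$ is upper semicontinuous. Counting dimensions in (b) gives
\begin{equation}\label{eq:count}
\textstyle\sum_{s(e)=x}f(r(e))\ge g(x)\ge f(x).
\end{equation}
The map $w$ is maximal exactly when the first inequality is an equality for all $x$.

Suppose there are no sinks and condition (5) of Theorem \ref{thm:graphs} holds. Then $J=A$, and \eqref{eq:count} reads $f\circ\varphi\ge g\ge f$ with $\varphi=rs^{-1}$. Let $x_1,x_2,\dots$ be the vertices of an $\varepsilon$-pseudoloop. For small $\varepsilon$, semicontinuity and compactness give $f(x_{i+1})\ge g(x_i)\ge f(x_i)$ cyclically, and also $f(x_2)\ge f(\varphi(x_1))$. Hence $f(\varphi(x_1))=g(x_1)$. Since $x_1$ is arbitrary, no Lyapunov form is strict. This recovers $(5)\Rightarrow(1)$ in Theorem \ref{thm:graphs}, now for every twist.
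\end{remark}

\begin{theorem}\label{thm:sharp}
For each $d\ge2$ there is a $d$-dimensional compact topological graph without sinks, twisted by a line bundle, such that $M_{\lfloor d/2\rfloor}(\OH)$ is finite but $\OH$ is not stably finite.
\end{theorem}

\begin{proof}
It suffices to treat $d=2k$. For odd $d$, add a disjoint $d$-cube with one untwisted loop at each point.

For $0\le l\le k$, let the vertex space consist of a point $u$ and copies $P_0,\dots,P_l$ of $\mathbb{CP}^k$. Put a loop at each point of each $P_i$, and twist these loops by the tautological line bundle $L$. Add an edge from each point of $P_i$ to the corresponding point of $P_{i+1}$, and one edge from $u$ to a point of $P_0$. Let $B_l$ be the resulting algebra. Here $J=C(P_0\sqcup\dots\sqcup P_l)$.

Let $I_i$ be the ideal generated by the vertices in $\{u\}\cup P_0\cup\dots\cup P_i$. Then $I_{-1}$ is Morita equivalent to $\mathbb C$. For $i\ge0$, the quotient $I_i/I_{i-1}$ is Morita equivalent to its corner at $P_i$, which is the algebra $C(S^{2k+1})$ of the circle bundle of $L$. So a non-zero projection over one of these subquotients has as its $K_0$-class a positive multiple of $[1_u]$ or $[1_{P_i}]$.

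Write $R=K^0(\mathbb{CP}^k)=\mathbb Z[y]/(y^{k+1})$, where $y=1-[L]$. By the six-term sequence \cite[Section 8]{Katsura04}, $K_1(B_l)$ and $K_0(B_l)$ are the kernel and cokernel of the map $R^{l+1}\to\mathbb Z\oplus R^{l+1}$ given by
\[ (\rho_0,\dots,\rho_l)\mapsto(-\rank\rho_0,\ y\rho_0-\rho_1,\ \dots,\ y\rho_{l-1}-\rho_l,\ y\rho_l). \]
The $K$-theory of the quotients is obtained, naturally, by deleting coordinates. Hence
\[ K_0(B_l/I_{i-1})=R/(y^{l-i+1}),\qquad [1_{P_i}]=y^{l-i}, \]
and $K_0(B_l)=R/(y^{l+2})$ with $[1_u]=y^{l+1}$.

A unital algebra is stably finite exactly when no non-zero projection over it has class zero. Each $[1_{P_i}]$ has infinite order in $K_0(B_l/I_{i-1})$. Considering the least $i$ such that $I_i$ contains a given projection, we see that $B_l/I_{-1}$ is stably finite. In the same way $B_l$ is stably finite for $l<k$. In contrast, $[1_u]=0$ in $K_0(B_k)$, so $B_k$ is not stably finite.

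Let $v\in M_k(B_k)$ be an isometry. It is unitary modulo $I_{-1}$, and its class in $K_1(B_k/I_{-1})$ has the form $(\rho,y\rho,\dots,y^k\rho)$. The image of this class in $K_1(B_k/I_{k-1})=K^1(S^{2k+1})=\mathbb Zy^k$ is $(\rank\rho)y^k$. This image is represented by a map $S^{2k+1}\to U(k)$, and $\pi_{2k+1}(U(k))$ is finite by Serre's theorem. So $\rank\rho=0$, and the class lifts to $K_1(B_k)$. Its index in $K_0(I_{-1})=\mathbb Z$ therefore vanishes, which forces $1-vv^*=0$. Thus $M_k(B_k)$ is finite.
\end{proof}

\begin{remark}
For $l<k$, the algebra $B_l$ is AF-embeddable by Theorem \ref{thm:main}. Yet $u$ lies on no $\varepsilon$-pseudoloop for small $\varepsilon$, and the source map is not injective when $l\ge1$. Without the twist, the same graph has an infinite algebra by Theorem \ref{thm:graphs}. So neither (4) nor (5) of Theorem \ref{thm:graphs} can be kept unchanged for general correspondences.
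\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997).

\bibitem{Brown} N. P. Brown, \emph{AF embeddability of crossed products of AF algebras by the integers}, J. Funct. Anal. 160 (1998).

\bibitem{BC} N. P. Brown and A. Ciuperca, \emph{Isomorphism of Hilbert modules over stably finite $C^*$-algebras}, J. Funct. Anal. 257 (2009).

\bibitem{BD} N. P. Brown and M. Dadarlat, \emph{Extensions of quasidiagonal $C^*$-algebras and $K$-theory}, Adv. Stud. Pure Math. 38 (2004).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Clarke} N. P. Clarke, \emph{A finite but not stably finite $C^*$-algebra}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem{Dadarlat} M. Dadarlat, \emph{AF-embeddings of residually finite dimensional $C^*$-algebras}, arXiv:1807.03230.

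\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory 23 (2001).

\bibitem{EK} G. A. Elliott and D. Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. 198 (2001).

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011).

\bibitem{Gabe} J. Gabe, \emph{Traceless AF embeddings and unsuspended $E$-theory}, Geom. Funct. Anal. 30 (2020).

\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{Kasparov} G. G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).

\bibitem{Katsura04} T. Katsura, \emph{On $C^*$-algebras associated with $C^*$-correspondences}, J. Funct. Anal. 217 (2004).

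\bibitem{Katsura07} T. Katsura, \emph{Ideal structure of $C^*$-algebras associated with $C^*$-correspondences}, Pacific J. Math. 230 (2007).

\bibitem{Li} H. Li, \emph{Twisted topological graph algebras}, Houston J. Math. 43 (2017).

\bibitem{Lima} R. P. Lima, \emph{AF embeddability of the $C^*$-algebra of a Deaconu--Renault groupoid}, arXiv:2407.16510.

\bibitem{Ozawa} N. Ozawa, \emph{Homotopy invariance of AF-embeddability}, Geom. Funct. Anal. 13 (2003).

\bibitem{PimsnerAFE} M. Pimsner, \emph{Embedding some transformation group $C^*$-algebras into AF-algebras}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem{PimsnerCorr} M. Pimsner, \emph{A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\mathbb Z$}, Fields Inst. Commun. 12 (1997).

\bibitem{PV} M. Pimsner and D. Voiculescu, \emph{Imbedding the irrational rotation $C^*$-algebra into an AF-algebra}, J. Operator Theory 4 (1980).

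\bibitem{Rieffel} M. A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. 46 (1983).

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987).

\bibitem{SchTG} C. Schafhauser, \emph{Finiteness properties of certain topological graph algebras}, arXiv:1409.0157.

\bibitem{SchCP} C. Schafhauser, \emph{Cuntz--Pimsner algebras, crossed products, and $K$-theory}, J. Funct. Anal. 269 (2015).

\bibitem{SchAF} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).

\bibitem{Survey} C. Schafhauser, \emph{On the AF embedding problem}, arXiv:2611.27471.

\bibitem{Spielberg} J. S. Spielberg, \emph{Embedding $C^*$-algebra extensions into AF algebras}, J. Funct. Anal. 81 (1988).

\bibitem{Voiculescu} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

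\bibitem{Willems} J. C. Willems, \emph{Dissipative dynamical systems, Part II: Linear systems with quadratic supply rates}, Arch. Rational Mech. Anal. 45 (1972).

\end{thebibliography}

\end{document}
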